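\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[left=3cm,top=3.5cm,right=3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=\textnormal{(\arabic*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\CH}{\mathcal H}
\newcommand{\CP}{\mathcal P}
\newcommand{\CU}{\mathcal U}
\newcommand{\PSHo}{\mathrm{PSH}_\omega}
\newcommand{\MA}{\mathrm{MA}}
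\newcommand{\env}{\mathrm P_\omega}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\nrm}{\|\cdot\|}

\begin{document}
\title{On the two problems of Lelong in non-archimedean geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the theorems of Josefson and Bedford--Taylor for varieties of any dimension over any complete non-archimedean field: locally pluripolar sets and negligible sets are globally pluripolar. We give two applications. First, the Green function of a non-pluripolar point is continuous on every smooth projective variety, and on every projective variety with the envelope property, as conjectured by Boucksom--Gubler--Martin. Second, Fekete points equidistribute on every set of rational points with non-pluripolar closure. The main proof uses neither resolution of singularities nor multiplier or test ideals.
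\end{abstract}
\maketitle

\section{Introduction}

Pluripolar sets are the null sets of pluripotential theory. Over $\mathbb C$, their usefulness rests on the answers to two questions of Lelong. Josefson \cite{Jos78} proved that a locally pluripolar set is globally pluripolar. Bedford and Taylor \cite{BT82} proved that a supremum of psh (plurisubharmonic) functions agrees with its usc envelope outside a pluripolar set. In this paper we answer both questions over every non-archimedean field.

Let $K$ be a complete non-archimedean field. It may be trivially, discretely or densely valued, and of any characteristic. Let $X$ be a projective variety over $K$, by which we mean that $X$ is irreducible and geometrically reduced. Fix an ample line bundle $L$ with a Fubini--Study metric, and call its curvature $\omega$. A \emph{Fubini--Study function} on $X^{\an}$ has the form $\frac1m\max_j\{\log|s_j|+c_j\}$, where $c_j\in\Q$ and the finitely many sections $s_j\in H^0(X,mL)$ have no common zero. An \emph{$\omega$-psh function} is a limit, not identically $-\infty$, of a decreasing sequence of such functions. A set is \emph{pluripolar} if some $\omega$-psh function equals $-\infty$ on it. Wu \cite{Wu26}, building on \cite{CLD}, introduced psh functions on arbitrary open subsets of $X^{\an}$ (see Section \ref{subsec:local}), so that Lelong's questions make sense in their original local form.

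\begin{theoremA}[Section \ref{subsec:proofA}]
Let $U\subset X^{\an}$ be a $\sigma$-compact open subset.
\begin{enumerate}
\item Let $\{u_i\}_{i\in I}$ be a nonempty family of psh functions on $U$ which is locally uniformly bounded above, and let $u=\sup_i u_i$. Then the negligible set $\{u<u^\star\}$ is pluripolar.
\item Let $S\subset U$. Suppose that each point of $U$ has an open neighborhood $W$ with a psh function $w$, finite on a dense subset of $W$, such that $S\cap W\subset\{w=-\infty\}$. Then $S$ is pluripolar.
\end{enumerate}
\end{theoremA}

No assumption is made on the singularities of $X$ or on the cardinality of $I$. The $\sigma$-compactness of $U$ cannot be dropped, and the density condition is automatic on the smooth locus (Remark \ref{rmk:hypotheses}).

On curves, sets of capacity zero are studied in \cite{BR10,Thu05}. In higher dimension, capacity was introduced in \cite{BFJ15} for smooth varieties over discretely valued fields of residue characteristic $0$. The closest earlier result is due to Boucksom and Jonsson \cite[Section 13]{BJ22}. They prove statement (1) for global $\omega$-psh functions when $K$ is algebraically closed and trivially valued, assuming the envelope property. For such $K$, that property has now been proved for unibranch varieties by Fang, Han and Xia \cite{FHX26}, following the work of Wu. We know of no earlier version of Theorem A in dimension at least two over a non-trivially valued field.

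\medskip

Unlike in complex geometry, a single point of $X^{\an}$ can be non-pluripolar. The \emph{Green function} of a point $x$ is $V_x=\sup\{\varphi \text{ $\omega$-psh}\mid\varphi(x)\le0\}$. Boucksom, Gubler and Martin \cite{BGM22} conjectured that $V_x$ is continuous when $x$ is non-pluripolar and $X$ is normal. They showed that this, together with the envelope property, produces fundamental solutions of the Monge--Amp\`ere equation.

\begin{theoremB}[Section \ref{sec:green}]
For $x\in X^{\an}$, the following are equivalent.
\begin{enumerate}
\item The point $x$ is not pluripolar.
\item For each $\epsilon>0$ there is a neighborhood of $x$ on which every $\omega$-psh function $\varphi$ satisfies $\varphi\le\varphi(x)+\epsilon$.
\end{enumerate}
If $X$ is smooth, or more generally if the envelope property holds, they are also equivalent to each of the following.
\begin{enumerate}[resume]
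\item The function $V_x$ is finite and continuous.
\item There is a continuous $\omega$-psh function $\varphi$ with $\MA(\varphi)=\delta_x$.
\end{enumerate}
\end{theoremB}

Here $\MA$ is normalized to have mass one. For the trivially valued case, see \cite[Theorems B and C]{BJ22}. We do not prove the envelope property for singular varieties, so for them the second half of Theorem B is conditional. It applies to the singular varieties treated in \cite{Wu26,FHX26}.

\medskip

Our second application is an analogue of the theorem of Berman, Boucksom and Witt Nystr\"om \cite{BBW11}. Let $S\subset X(K)$ and $f\in C^0(X^{\an})$. Choose a basis $s_1,\dots,s_{N_m}$ of $H^0(X,mL)$, and for $P=(x_1,\dots,x_{N_m})\in S^{N_m}$ put
\[
|\det P|_f=|\det(s_i(x_j))|\,e^{-m\sum_jf(x_j)},\qquad \mu_P=\frac1{N_m}\sum_j\delta_{x_j}.
\]
A sequence $P_m\in S^{N_m}$ is \emph{asymptotically Fekete} if $\log|\det P_m|_f$ is within $o(mN_m)$ of its supremum over $S^{N_m}$.

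\begin{theoremC}[Section \ref{sec:fekete}]
Assume that the closure of $S$ in $X^{\an}$ is not pluripolar. As $\psi$ increases through the Fubini--Study functions with $\psi\le f$ on $S$, the measures $\MA(\psi)$ converge weakly to a probability measure $\mu_{S,f}$. For every asymptotically Fekete sequence, $\mu_{P_m}$ converges weakly to $\mu_{S,f}$.
\end{theoremC}

This applies, for instance, to $S=X(\Q_p)$ as soon as $X$ has a smooth $\Q_p$-point (Remark \ref{rmk:padic}). Equidistribution was proved in \cite{BE21,BGM22} for configurations ranging over the whole Berkovich space.

\medskip

We now describe the proof of Theorem A. The arguments of \cite{BT82,BJ22} compute Monge--Amp\`ere measures of extremal functions, and so they need to know beforehand that $u^\star$ is psh. We avoid this by combining two elementary estimates.

The first one turns a bound on energies into a pointwise bound. If $\varphi\le\psi$ have almost the same energy, a dimension count produces a normalized $\omega$-psh function $\rho$ with $\psi-\varphi\le\epsilon(4-\rho)$ (Lemma \ref{lem:key}). A bounded increasing sequence therefore converges uniformly wherever a suitable $\rho$ is bounded. The count is in the spirit of Kodaira's lemma and of Josefson's use of Siegel's lemma. Related complex statements, proved with Monge--Amp\`ere measures, appear in \cite{DDL21,GT22}.

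The second one controls $u^\star$. On the smooth locus we push each point $y$ to the point $y_r$ given by the polydisc of radius $r$ around it, as in the contractions of \cite[Chapter 6]{Ber90}. Psh functions increase under this operation, and normalized ones are uniformly bounded on the points $y_r$ (Proposition \ref{prop:thick}). Hence $y\mapsto u(y_r)$ is a continuous majorant of $u$. It plays the role of a convolution, and letting $r\to0$ gives the theorem for global families.

To reach local families, we show that locally $\omega$-psh functions are $\omega$-psh (Proposition \ref{prop:locglob}). This is proved in \cite[Theorem C]{Wu26} for discretely or trivially valued fields under the envelope property, and we need it without these hypotheses.

\medskip

Section \ref{sec:prelim} collects definitions and the results that we quote. The two estimates are proved in Sections \ref{sec:thick} and \ref{sec:energy}, and Theorem A in Section \ref{sec:negligible}. Sections \ref{sec:green} and \ref{sec:fekete} contain the applications.

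\subsection*{Notations and Conventions}
\begin{itemize}
\item We write $n=\dim X\ge1$, $R_m=H^0(X,mL)$ and $N_m=\dim_KR_m$. The smooth locus of $X$ is $X_{\sm}$.
\item For $s\in R_m$, the continuous function $|s|$ on $X^{\an}$ is its pointwise norm in the fixed metric.
\item If $K$ is non-trivially valued, we rescale the valuation so that $\mathbb Z\subset\log|K^\times|$.
\item We abbreviate upper and lower semicontinuous to usc and lsc. The least usc majorant of $u$ is $u^\star$. An unadorned $\sup$ of a function is taken over $X^{\an}$.
\end{itemize}

\subsection*{Usage of AI}
The arguments and the text of this paper were produced by an AI model.

\section{Preliminaries}\label{sec:prelim}

\subsection{$\omega$-psh functions}
Let $\CH$ be the set of Fubini--Study functions and $\PSHo$ the set of $\omega$-psh functions. The set $\CH$ contains the rational constants and is stable under finite maxima and rational convex combinations. It spans a dense subspace of $C^0(X^{\an})$. See \cite[Section 5]{BE21}.

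\begin{lemma}\label{lem:criterion}
Let $\varphi\not\equiv-\infty$ be the limit of a decreasing sequence of continuous functions $f_j$. Then $\varphi\in\PSHo$ if and only if, for each continuous $f>\varphi$, there is $\psi\in\CH$ with $\varphi<\psi<f$.
\end{lemma}
\begin{proof}
If $\psi_j\in\CH$ decreases to $\varphi$, then $\psi_j+1/j<f$ for large $j$ by compactness. Conversely, choose inductively $\psi_j\in\CH$ with $\varphi<\psi_j<\min\{f_j+1/j,\psi_{j-1}\}$.
\end{proof}

Consequently $\PSHo$ is stable under adding real constants, finite maxima, rational convex combinations and limits of decreasing sequences, provided that the result is not identically $-\infty$. In particular it contains $\frac1m\max_j\{\log|s_j|+c_j\}$ whenever the $s_j\in R_m$ are not all zero.

For $f\in C^0(X^{\an})$, the lemma also gives
\[
\env(f)\coloneqq\sup\{\varphi\in\PSHo\mid\varphi\le f\}=\sup\{\psi\in\CH\mid\psi<f\}.
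\]
This function is bounded and lsc. The \emph{envelope property} is the statement that it is continuous for every $f$ (see \cite[Lemma 7.30]{BE21} for an equivalent form).

\subsection{Local psh functions}\label{subsec:local}
\begin{definition}
Let $U\subset X^{\an}$ be open. A real-valued function on $U$ is \emph{psh PL} if near each point it equals a finite maximum $\max_i\{a_i\log|f_i|+c_i\}$, where $a_i\in\Q_{>0}$, $c_i\in\Q$, and the $f_i$ are rational functions regular at that point. A function on $U$ is \emph{psh} if it is locally the limit of a decreasing sequence of psh PL functions, and is not identically $-\infty$ on any connected component.
\end{definition}

This class contains the psh functions of \cite[Definition 3.8]{Wu26}. A \emph{potential} of $\omega$ is a function $g=-\frac1k\log|\tau|$, with $\tau\in R_k$, on an open set where $\tau$ does not vanish. A function $\varphi$ is \emph{locally $\omega$-psh} (resp.\ \emph{locally $\omega$-psh PL}) if near each point $\varphi+g$ is psh (resp.\ psh PL) for some potential $g$.

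\begin{thm}[{\cite[Theorem 3.23 and Proposition 2.11]{Wu26}}]\label{thm:PL}
A locally $\omega$-psh PL function on $X^{\an}$ is a uniform limit of elements of $\CH$.
\end{thm}

This is the locality of semipositivity for model metrics; see also \cite{CLD,GM19}. The trivially valued case reduces to the other one by a ground field extension \cite[Theorem 7.32]{BE21}.

\subsection{Volumes and energy}
An ultrametric norm on a $K$-vector space $V$ of dimension $N$ induces a norm on $\bigwedge^NV$, namely $\det\|\beta\|=\inf\{\prod_i\|v_i\|\mid\beta=v_1\wedge\dots\wedge v_N\}$. For two norms, put
\[
\vol(\nrm,\nrm')=\log\bigl(\det\|\beta\|/\det\|\beta\|'\bigr),\qquad\beta\ne0.
\]
We use two facts from \cite[Sections 1 and 2]{BE21}. First, $\vol$ is the sum of its values on a subspace and on the quotient, with the induced norms. Second, any two norms have a common basis $(e_i)$ for which both satisfy $\|\sum a_ie_i\|\ge e^{-1}\max_i|a_i|\|e_i\|$. This holds because diagonalizable norms are dense, and any two of them are diagonal in a common basis.

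\begin{lemma}\label{lem:norms}
Let $\nrm'\le\nrm$ be norms on $V$, and let $t>0$. Then $\nrm\le e^{t+1}\nrm'$ on a subspace of codimension at most $(\vol(\nrm,\nrm')+N)/t$.
\end{lemma}
\begin{proof}
Take a basis as above. The numbers $\log(\|e_i\|/\|e_i\|')$ are nonnegative, and their sum is at most $\vol(\nrm,\nrm')+N$. Take the span of those $e_i$ for which this number is at most $t$.
\end{proof}

For a bounded function $f$ on $X^{\an}$ and $s\in R_m$, set
\[
\|s\|_{mf}=\sup|s|e^{-mf},\qquad E_m(f)=\frac{\vol(\nrm_0,\nrm_{mf})}{mN_m}.
\]
Then $E_m$ is nondecreasing and $E_m(f+c)=E_m(f)+c$. For $\psi\in\CH$, the limit $E(\psi)=\lim_mE_m(\psi)$ exists \cite[Theorem 9.8]{BE21}. For a bounded $\varphi\in\PSHo$ we put
\[
E(\varphi)=\inf\{E(\psi)\mid\psi\in\CH,\ \psi>\varphi\}.
\]
This is a nondecreasing extension of $E$.

The remaining facts are needed only for Theorems B and C. On $\CH$, the functional $E$ is the normalized Monge--Amp\`ere energy \cite[Theorem A]{BE21}.

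\begin{thm}[{\cite[Sections 1 and 2]{BJ23}}]\label{thm:BJ}
\leavevmode
\begin{enumerate}
\item There is a constant $C$ such that $\int\psi\,\MA(0)\ge\sup\psi-C$ for all $\psi\in\CH$.
\item For each $h$ in the span of $\CH$ there is a constant $C_h$ such that, for all $\psi\in\CH$ and $|t|\le1$,
\[
\sup\{E(\psi')\mid\psi'\in\CH,\ \psi'\le\psi+th\}\ge E(\psi)+t\int h\,\MA(\psi)-C_ht^2.
\]
\end{enumerate}
\end{thm}

These are the submean value property and the uniform differentiability property of \emph{loc.\ cit.} The latter rests on \cite{BGM22}. Neither requires the envelope property.

\section{Thickening of points}\label{sec:thick}

\subsection{Charts}
A \emph{chart} consists of sections $z_0,\dots,z_n\in R_k$ without common zero, and a nonempty affine open subset $Y\subset\{z_0\ne0\}$ on which the finite morphism $\pi=[z_0:\dots:z_n]\colon X\to\BP^n$ is \'etale. We write $t_i=z_i/z_0$. Let $\eta$ be the Gauss norm on $K[t]=K[t_1,\dots,t_n]$, and let $\Sigma=\pi^{-1}(\eta)$. This is a finite subset of $Y^{\an}$.

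\begin{lemma}\label{lem:charts}
The open sets $Y$ of all charts cover $X_{\sm}$.
\end{lemma}
\begin{proof}
Let $p\in X_{\sm}$ be a closed point. Choose $f_1,\dots,f_n\in\mathcal O_{X,p}$ whose differentials form a basis of $\Omega_{X/K,p}$. Choose a section $z_0$ of a multiple of $L$ with $z_0(p)\neq0$, and let $D$ be its divisor. As $\dim D=n-1$, for sufficiently divisible $k$ the bundle $kL|_D$ has $n$ sections without common zero. Replace $z_0$ by its power in $R_k$. For large $k$, Serre vanishing lets us lift these sections to $z_1,\dots,z_n\in R_k$ with $z_i/z_0\equiv f_i$ modulo $\mathfrak m_p^2$. Then $\pi$ is \'etale at $p$.
\end{proof}

\subsection{A uniform lower bound}
\begin{prop}\label{prop:thick}
Fix a chart and a compact set $Q\subset Y^{\an}$. There are $r_0\in(0,1)$ and a continuous map $Q\times[0,r_0]\to Y^{\an}$, $(y,r)\mapsto y_r$, with $y_0=y$ and the following properties.
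\begin{enumerate}
\item For $\varphi\in\PSHo$ and $y\in Q$, the function $r\mapsto\varphi(y_r)$ is nondecreasing.
\item For $\psi\in\CH$ and $\log r\in\Q$, the function $y\mapsto\psi(y_r)$ is locally $\omega$-psh PL on $\interior(Q)$.
\item For each $r>0$ there is a constant $C_r$ such that $\varphi(y_r)\ge\sup\varphi-C_r$ for all $\varphi\in\PSHo$ and $y\in Q$.
\end{enumerate}
Moreover:
\begin{enumerate}[resume]
\item There is a constant $C_\Sigma$ such that $\varphi\ge\sup\varphi-C_\Sigma$ on $\Sigma$ for all $\varphi\in\PSHo$. For $s\in R_m$, the function $|s|/\max_i|z_i|^{m/k}$ attains its maximum on $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
The space $Y^{\an}$ is connected, locally connected and locally compact \cite[Chapters 2 and 3]{Ber90}. We may therefore enlarge $Q$ so that it is connected and contains $\Sigma$.

\smallskip
\textbf{Step 1.} We construct $y_r$. Since $K[Y]$ is \'etale over $K[t]$, there is a unique homomorphism of $K$-algebras
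\[
K[Y]\to K[Y][[T_1,\dots,T_n]],\qquad f\mapsto\sum_\alpha(D^\alpha f)T^\alpha,
\]
with $D^0f=f$ and $t_i\mapsto t_i+T_i$. We claim that there is $B\ge1$ such that each $f\in K[Y]$ satisfies $\sup_Q|D^\alpha f|\le C_fB^{|\alpha|}$ for some constant $C_f$.

Write $K[Y]=K[t][w_1,\dots,w_q]/(F_1,\dots,F_q)$ with invertible Jacobian matrix $\partial F/\partial w$, and put $W=\sum_{\alpha\ne0}(D^\alpha w)T^\alpha$. The equation $F(t+T,w+W)=0$ can be rewritten as $W=G(T,W)$. Here $G$ is a vector of polynomials over $K[Y]$ involving only monomials $T^\beta W^\gamma$ with $2|\beta|+|\gamma|\ge2$. Let $b\ge1$ bound the coefficients of $G$ on $Q$. Induction on $|\alpha|\ge 1$ gives $\sup_Q|D^\alpha w_i|\le b^{2|\alpha|-1}$. The claim follows with $B=b^2$, because the functions satisfying it form a subalgebra.

For $y\in Q$ and $0\le r\le r_0\le1/(2B)$, define
\[
|f(y_r)|=\max_\alpha|D^\alpha f(y)|\,r^{|\alpha|}.
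\]
By Gauss's lemma this is a multiplicative seminorm on $K[Y]$. The terms tend to $0$ uniformly as $|\alpha|\to\infty$, so $y_r$ depends continuously on $(y,r)$. We also have
\begin{equation}\label{eq:small}
|f(y)|\le|f(y_r)|\le\max\{|f(y)|,C_fBr\}.
\end{equation}

Let $g=-\frac1k\log|z_0|$. For $\psi\in\CH$ we can write $\psi+g=\frac1m\max_j\{\log|f_j|+c_j\}$ with $f_j\in K[Y]$, and this function is bounded on $Q$. Applying \eqref{eq:small} with $\psi=0$, we can decrease $r_0$ so that $g(y_r)=g(y)$ on $Q\times[0,r_0]$. Then, for every $\psi\in\CH$ and $r>0$,
\[
\psi(y_r)+g(y)=\frac1m\max_{j,\alpha}\{\log|D^\alpha f_j(y)|+|\alpha|\log r+c_j\},
\]
and only finitely many $\alpha$ matter on $Q$. This proves (1) and (2).

\smallskip
\textbf{Step 2.} We prove (3). Fix $r>0$, and let $M\ge1$ bound the $|t_i|$ on $Q$. If $P\in K[t]$ has degree at most $e$, then
\begin{equation}\label{eq:poly}
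(r/M)^e|P(\eta)|\le|P(y_r)|\le M^e|P(\eta)|\qquad\text{for }y\in Q.
\end{equation}
The upper bound holds because $|t_i(y_r)|\le M$. The lower bound follows by taking Gauss norms in the Taylor expansion $P=\sum_\alpha D^\alpha P(y)\,(t-t(y))^\alpha$.

Let $0\ne s\in R_{km}$, $f=s/z_0^m$ and $d=\deg\pi$. Let $Z^d+a_1Z^{d-1}+\dots+a_d$ be the characteristic polynomial of $f$ over $K(t)$, and put $a_0=1$. Each $s/z_i^m$ is integral over the corresponding affine chart of $\BP^n$, so $a_j$ is a polynomial of degree at most $jm$. Also $a_d\ne0$.

For an absolute value $\zeta$ on $K(t)$, let $\lambda_1(\zeta)\ge\dots\ge\lambda_d(\zeta)$ be the logarithms of the absolute values of the roots. They are the successive slopes of the concave envelope of $j\mapsto\log|a_j(\zeta)|$. With $A=d\log(M/r)$, inequality \eqref{eq:poly} gives
\[
|\lambda_j(\pi(y_r))-\lambda_j(\eta)|\le2Am\qquad\text{for }y\in Q,\ 1\le j\le d.
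\]
The number $\log|f(y_r)|$ is one of the $\lambda_j(\pi(y_r))$. So the continuous function $y\mapsto\log|f(y_r)|$ takes its values in a union of $d$ intervals of length $4Am$. As $Q$ is connected, its oscillation is at most $4dAm$. Every root is a conjugate of $f$, so some $y'\in\Sigma\subset Q$ has $\log|f(y')|=\lambda_1(\eta)$. Since $|f(y'_r)|\ge|f(y')|$, we get
\begin{equation}\label{eq:lower}
\log|f(y_r)|\ge\lambda_1(\eta)-4dAm\qquad\text{for all }y\in Q.
\end{equation}

On the other hand, $|f|\le\max_{j\ge1}|a_j|^{1/j}\le e^{\lambda_1(\eta)}\max\{1,|t_1|,\dots,|t_n|\}^m$ on $Y^{\an}$. As $Y^{\an}$ is dense in $X^{\an}$, this says that
\begin{equation}\label{eq:upper}
|s|\le e^{\lambda_1(\eta)}\max_i|z_i|^m\quad\text{on }X^{\an},\qquad\text{with equality at }y'.
\end{equation}
We have $\log|s(y_r)|=\log|f(y_r)|-kmg(y)$, and $g$ is bounded on $Q$. Hence \eqref{eq:lower} and \eqref{eq:upper} give $\log|s(y_r)|\ge\sup\log|s|-C_rkm$, with $C_r$ independent of $s$, $m$ and $y$. Taking maxima and decreasing limits proves (3).

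\smallskip
\textbf{Step 3.} Let $y\in\Sigma$. Since $|D^\alpha P(\eta)|\le|P(\eta)|$ for $P\in K[t]$, the path $r\mapsto y_r$ stays in the finite set $\Sigma$. It is therefore constant, and the first part of (4) follows from (3). The second part is \eqref{eq:upper} applied to $s^k$.
\end{proof}

From now on we fix one chart and one point $o\in\Sigma$, and we put
\[
\CP=\{\rho\in\PSHo\mid\rho\le0,\ \rho(o)\ge-C_\Sigma\}.
\]
By Proposition \ref{prop:thick} and Lemma \ref{lem:criterion}, this set has the following properties.
\begin{itemize}
\item It contains every $\rho\in\PSHo$ with $\sup\rho=0$.
\item If $\rho_1,\rho_2,\ldots\in\CP$, then $\sum_{j\ge1}2^{-j}\rho_j\in\CP$.
\item For any chart, any $Q$ and any $r\in(0,r_0]$, it is uniformly bounded on $\{y_r\mid y\in Q\}$.
\end{itemize}
In particular, a countable union of pluripolar sets is pluripolar.

\section{From energy to pointwise estimates}\label{sec:energy}

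\begin{lemma}\label{lem:key}
Let $\varphi\le\psi$ be elements of $\CH$ with values in $[-1,1]$, and let $\epsilon\in\Q\cap(0,1)$. If $E(\psi)-E(\varphi)<\epsilon^{n+1}$, then there is $\rho\in\CP$ such that
\[
\psi-\varphi\le\epsilon(4-\rho)\qquad\text{on }X^{\an}.
\]
\end{lemma}

\begin{proof}
Write $\psi=\frac1k\max_{1\le j\le q}\{\log|\tau_j|+c_j\}$ with $\tau_j\in R_k$. We have no control on $q$, so we merge the $\tau_j$ into one section by Kronecker's method of indeterminates. For a polynomial $S=\sum_\beta s_\beta\xi^\beta$ in $\xi_1,\dots,\xi_q$ with coefficients in some $R_m$, define a function on $X^{\an}$ by
\[
|S|=\max_\beta|s_\beta|\,e^{c\cdot\beta}.
\]
Gauss's lemma gives $|SS'|=|S||S'|$. The polynomial $\Theta=\sum_j\tau_j\xi_j$ satisfies $|\Theta|=e^{k\psi}$.

Take $m$ large such that $\ell=\epsilon m$ and $a=(m-\ell)/k$ are positive integers. By Lemma \ref{lem:norms}, there is a subspace $V\subset R_m$ on which
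\begin{equation}\label{eq:V}
\nrm_{m\varphi}\le e^{\epsilon m+1}\nrm_{m\psi},
\end{equation}
and whose codimension is at most $N_m\bigl(E_m(\psi)-E_m(\varphi)+1/m\bigr)/\epsilon$. Since $N_\ell/N_m\to\epsilon^n$, this is less than $N_\ell$ for large $m$. The $K(\xi)$-linear map
\[
R_\ell\otimes_KK(\xi)\to(R_m/V)\otimes_KK(\xi),\qquad S\mapsto S\Theta^a,
\]
then has a nonzero kernel. Clearing denominators, we find a nonzero polynomial $S$ with coefficients in $R_\ell$ such that all coefficients of $S\Theta^a$ lie in $V$.

The function $\sigma=\frac1\ell\log|S|$ is $\omega$-psh, and $\frac1m\log|S\Theta^a|=\epsilon\sigma+(1-\epsilon)\psi$. Applying \eqref{eq:V} to each coefficient of $S\Theta^a$ gives
\[
\epsilon\sigma+(1-\epsilon)\psi-\varphi\le\epsilon+\frac1m+\epsilon\sup(\sigma-\psi).
\]
As $|\psi|\le1$ and $1/m\le\epsilon$, the lemma follows with $\rho=\sigma-\sup\sigma$.
\end{proof}

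\begin{prop}\label{prop:key}
Let $\varphi\le w$ be $\omega$-psh functions with values in $[-1,0]$, and let $\epsilon\in\Q\cap(0,1)$. If $E(w)-E(\varphi)<\epsilon^{n+1}$, then there are $\psi\in\CH$ and $\rho\in\CP$ such that
\[
w\le\psi\le\varphi+2\epsilon(4-\rho).
\]
\end{prop}
\begin{proof}
By Lemma \ref{lem:criterion} and the definition of $E$, there is $\psi\in\CH$ with $w<\psi<1$ and $E(\psi)-E(\varphi)<\epsilon^{n+1}$. For the same reason, there is a sequence $\psi=\varphi_0>\varphi_1>\cdots$ in $\CH$ with limit $\varphi$ and with $E(\varphi_j)-E(\varphi)<(2^{-j}\epsilon)^{n+1}$. Lemma \ref{lem:key} gives $\rho_j\in\CP$ with $\varphi_j-\varphi_{j+1}\le2^{-j}\epsilon(4-\rho_j)$. Sum over $j\ge0$ and take $\rho=\sum_{j\ge0}2^{-j-1}\rho_j$.
\end{proof}

\section{Negligible sets}\label{sec:negligible}

\subsection{Global families}
The following is a quantitative form of Theorem A (1) for $\omega$-psh functions.

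\begin{thm}\label{thm:global}
Let $\CU\subset\PSHo$ be nonempty, uniformly bounded and stable under finite maxima. Let $u$ be its pointwise supremum.
\begin{enumerate}
\item There is $\rho\in\PSHo$, with $\rho\le-1$, such that for each $\delta>0$ there are $\varphi\in\CU$ and $\psi\in\CH$ with
\[
u^\star+\delta\rho\le\varphi\qquad\text{and}\qquad|u^\star-\psi|\le-\delta\rho\qquad\text{on }X^{\an}.
\]
In particular, $u=u^\star$ on $\{\rho>-\infty\}$, and the restriction of $u$ to each set $\{\rho\ge-C\}$ is continuous.
\item In the setting of Proposition \ref{prop:thick}, the function $(y,r)\mapsto u(y_r)$ is continuous on $Q\times(0,r_0]$. For $y\in\interior(Q)$, it decreases to $u^\star(y)$ as $r$ decreases to $0$.
\item The function $u^\star$ is locally $\omega$-psh on $X_{\sm}^{\an}$.
\end{enumerate}
\end{thm}

\begin{proof}
After adding a constant and multiplying by a small positive rational number, we may assume that all members of $\CU$ take values in $[-1,0]$. We comment below on the effect of this rescaling on $\psi$.

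\smallskip
\textbf{Step 1.} We extract a sequence. Put $\epsilon_j=4^{-j}$. Choose an increasing sequence $(\varphi_j)_{j\ge1}$ in $\CU$ with $E(\varphi_j)>\sup_{\CU}E-\epsilon_j^{n+1}$, and let $v$ be its limit. Proposition \ref{prop:key} gives $\psi_j\in\CH$ and $\rho_j\in\CP$ with
\[
\varphi_j\le\varphi_{j+1}\le\psi_j\le\varphi_j+2\epsilon_j(4-\rho_j).
\]
Let $\rho'=\sum_j2^{-j}\rho_j\in\CP$. Then $4-\rho_j\le2^j(4-\rho')$, and summing gives
\begin{equation}\label{eq:conv}
0\le v-\varphi_j\le2^{2-j}(4-\rho'),\qquad|v-\psi_j|\le2^{2-j}(4-\rho').
\end{equation}

\smallskip
\textbf{Step 2.} We prove (2). Take any chart, a compact set $Q$ in it, and $r\in(0,r_0]$. For $w\in\CU$, apply Proposition \ref{prop:key} to $\varphi_j\le\max\{w,\varphi_j\}$. Since $\CP$ is uniformly bounded at $y_r$, we get $w(y_r)\le\varphi_j(y_r)+O(\epsilon_j)$. Hence
\[
u(y_r)=v(y_r)\qquad\text{for }y\in Q,\ 0<r\le r_0.
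\]
For each $r_1>0$, the function $\rho'(y_r)$ is bounded on $Q\times[r_1,r_0]$. By \eqref{eq:conv}, $\psi_j(y_r)$ converges to $v(y_r)$ uniformly on this set. So $u(y_r)$ is continuous on $Q\times(0,r_0]$.

By Proposition \ref{prop:thick} (1), $u(y_r)$ is nondecreasing in $r\in[0,r_0]$. Thus for $r>0$ the function $y\mapsto u(y_r)$ is a continuous majorant of $u$ on $Q$, and $u^\star(y)\le u(y_r)$ on $\interior(Q)$. Since $y_r\to y$, we also have $\lim_{r\to0}u(y_r)\le u^\star(y)$. This proves (2).

\smallskip
\textbf{Step 3.} We prove (1). Let $x\in X_{\sm}^{\an}$ with $\rho'(x)>-\infty$. By Lemma \ref{lem:charts}, we can choose the chart and $Q$ so that $x\in\interior(Q)$. We have $\rho'(x_r)\ge\rho'(x)$, so \eqref{eq:conv} shows that $\psi_j(x_r)\to v(x_r)$ uniformly for $r$ in the closed interval $[0,r_0]$. Hence $v(x_r)$ is continuous at $r=0$, and Step 2 gives $u^\star(x)=v(x)$.

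Choose a nonzero $\tau\in R_k$ vanishing on $X\smallsetminus X_{\sm}$. Let $\sigma=\frac1k\log|\tau|-\frac1k\sup\log|\tau|$ and $\rho=\frac12(\rho'+\sigma)-2$. Then $4-\rho'\le-2\rho$, and $u^\star=v$ wherever $\rho$ is finite. So \eqref{eq:conv} gives both inequalities in (1) for the rescaled family.

\smallskip
\textbf{Step 4.} We return to the original family. Statement (2) and the first inequality in (1) are unaffected by the rescaling. For the second inequality, let $(\varphi_j)$ now be a sequence in the original family with $u^\star+\rho/j\le\varphi_j$. Let $(\psi_{j,i})_i$ be a uniformly bounded sequence in $\CH$ decreasing to $\varphi_j$. Rescale $\varphi_j$ and the $\psi_{j,i}$ as before. By Lemma \ref{lem:criterion} and compactness, the energies of the rescaled $\psi_{j,i}$ tend to that of the rescaled $\varphi_j$. Proposition \ref{prop:key} therefore gives an index $i(j)$ and $\rho_j''\in\CP$ with
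\[
0\le\psi_{j,i(j)}-\varphi_j\le4^{-j}(4-\rho_j'').
\]
Replace $\rho$ by $\frac12(\rho+\sum_j2^{-j}\rho_j'')-2$. Then both inequalities in (1) hold, with $\varphi=\varphi_j$ and $\psi=\psi_{j,i(j)}$ for $j$ large.

\smallskip
\textbf{Step 5.} We prove (3). Take $r_j$ decreasing to $0$ with $\log r_j\in\Q$. The function $\rho$ is bounded on $\{y_{r_j}\mid y\in Q\}$. By (1) and Proposition \ref{prop:thick} (2), there are locally $\omega$-psh PL functions $w_j$ on $\interior(Q)$ with
\[
u(y_{r_j})+2^{-j}\le w_j(y)\le u(y_{r_j})+2^{1-j}.
\]
By (2), they decrease to $u^\star$.
\end{proof}

\subsection{From local to global functions}
The next proof needs to confine a maximum to a small open set. In \cite[Section 6]{Wu26} this is done with a strictly psh function, whose construction requires a countable dense subfield. We use instead the classical fact that a convex function is differentiable almost everywhere.

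\begin{prop}\label{prop:locglob}
Every locally $\omega$-psh function $\varphi$ on $X^{\an}$ is $\omega$-psh.
\end{prop}
\begin{proof}
Choose a finite open cover $(V_\alpha)$ such that, on a neighborhood of $\overline{V_\alpha}$, the function $\varphi$ is the limit of a decreasing sequence $(w_{\alpha,j})_j$ of locally $\omega$-psh PL functions. Using a partition of unity, we see that $\varphi$ is the limit of a decreasing sequence of continuous functions.

It suffices to prove that $\varphi\le\env(f)$ for each continuous $f>\varphi$. Indeed, apply this to $f-2\delta$ with $\delta>0$ small and rational. By compactness there is $\psi\in\CH$ with $\psi<f-2\delta$ and $\varphi<\psi+\delta$, and Lemma \ref{lem:criterion} applies.

Suppose then that $\varphi-\env(f)$ is positive somewhere. Choose closed sets $F_\alpha\subset V_\alpha$ covering $X^{\an}$. The compact set $\bigcup_\alpha F_\alpha\times(X^{\an}\smallsetminus V_\alpha)$ avoids the diagonal, so finitely many $\psi_1,\dots,\psi_q\in\CH$ separate all its pairs. Each fibre of $(\psi_1,\dots,\psi_q)\colon X^{\an}\to\R^q$ is then contained in some $V_\alpha$. For $t$ in the simplex $\{t_i>0,\ \sum t_i<1\}$, set
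\[
\varphi_t=(1-\epsilon)\varphi+\epsilon\sum_it_i\psi_i,\qquad\Phi(t)=\max_{X^{\an}}\bigl(\varphi_t-\env(f)\bigr).
\]
The maximum exists because $\varphi_t-\env(f)$ is usc. We take $\epsilon>0$ rational and so small that $\varphi_t<f$ and $\Phi(t)>0$ for all $t$.

The function $\Phi$ is convex. At a point $t$ where it is differentiable, every maximizer $x$ satisfies $\epsilon\psi_i(x)=\partial_i\Phi(t)$ for all $i$. So all maximizers lie in a single $V_\alpha$. After moving $t$ to a nearby rational point, we find a rational $c>0$ with
\[
c<\Phi(t)\qquad\text{and}\qquad\varphi_t-c<\env(f)\quad\text{on }X^{\an}\smallsetminus V_\alpha.
\]
Let $w=(1-\epsilon)w_{\alpha,j}+\epsilon\sum_it_i\psi_i-c$. By compactness, for large $j$ we have $w<f$ on $\overline{V_\alpha}$ and $w<\env(f)$ on $\partial V_\alpha$. Again by compactness, there is $\psi\in\CH$ with $\psi<f$ everywhere and $w<\psi$ on $\partial V_\alpha$.

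The function equal to $\max\{\psi,w\}$ on $V_\alpha$ and to $\psi$ elsewhere is locally $\omega$-psh PL and less than $f$. By Theorem \ref{thm:PL}, it is at most $\env(f)$. Hence $\varphi_t-c\le w\le\env(f)$ on $V_\alpha$ as well. This contradicts $c<\Phi(t)$.
\end{proof}

\begin{cor}\label{cor:smooth}
If $X$ is smooth, the envelope property holds.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:global} (3) to the $\omega$-psh functions $\varphi$ with $\min f\le\varphi\le f$. By Proposition \ref{prop:locglob}, $\env(f)^\star$ is $\omega$-psh. It is at most $f$, so it equals the lsc function $\env(f)$.
\end{proof}

The following gluing is a variant of \cite[Proposition 3.28]{Wu26}.

\begin{lemma}\label{lem:glue}
Let $U\subset X^{\an}$ be open and $x\in U$. There are an open neighborhood $W\subset U$ of $x$, a potential $g$ on $W$ and $\delta\in\Q_{>0}$ with the following property. For each psh function $u\colon U\to[-1,0]$, there is $\varphi_u\in\PSHo$ equal to $\delta(u-1)-g$ on $W$. The functions $\varphi_u$ are uniformly bounded.
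\end{lemma}
\begin{proof}
A basic neighborhood of $x$ is defined by finitely many strict upper and lower bounds on the absolute values of regular functions. After inverting those that do not vanish at $x$, we need only upper bounds. So there are $\tau,s_1,\dots,s_q\in R_k$ and $c_i\in\Q$ such that, with $g=-\frac1k\log|\tau|$ and $h=\frac1k\max_i\{\log|s_i|+c_i\}$, we have
\[
x\in V\coloneqq\{\tau\ne0,\ h+g<0\}\subset U.
\]
Adding further sections with very negative constants, we may assume that $h\in\CH$. Then $h+g$ tends to $+\infty$ along $\{\tau=0\}$, so its sublevel sets are compact.

Choose $\delta$ with $(h+g)(x)<-2\delta$, and let $W=\{h+g<-2\delta\}$. Put $\varphi_u=\max\{h,\delta(u-1)-g\}$ on $V$ and $\varphi_u=h$ elsewhere. This function equals $h$ outside the compact subset $\{h+g\le-\delta\}$ of $V$, so it is locally $\omega$-psh. Proposition \ref{prop:locglob} shows that it is $\omega$-psh, and the other assertions are clear.
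\end{proof}

\subsection{Proof of Theorem A}\label{subsec:proofA}
The set $U$ is $\sigma$-compact, and countable unions of pluripolar sets are pluripolar. So it suffices to show that each $x\in U$ has a neighborhood meeting the given set in a pluripolar set.

For (1), shrink $U$ and subtract a constant so that all $u_i\le0$. Let $W$ be given by Lemma \ref{lem:glue}. For an integer $k\ge1$, apply that lemma to the functions $\max\{u_i/k,-1\}$. Then apply Theorem \ref{thm:global} (1) to the finite maxima of the resulting $\omega$-psh functions. We find that $\max\{u,-k\}=\max\{u^\star,-k\}$ on $W$ outside a pluripolar set. Taking the union of these sets over $k$ proves (1).

For (2), shrink $W$ and subtract a constant so that $w\le0$. The function
\begin{equation}\label{eq:twovalues}
u=\sup_{j\ge1}\max\{w/j,-1\}
\end{equation}
equals $-1$ on $\{w=-\infty\}$ and $0$ elsewhere. Since $w$ is finite on a dense set, $u^\star=0$. Thus $S\cap W\subset\{u<u^\star\}$, and the local statement just proved applies. \qed

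\begin{remark}\label{rmk:hypotheses}
(1) Suppose that the residue field is uncountable. Let $U\subset(\BP^1)^{\an}$ be the union of the residue discs with a rational center, and let $S$ consist of one $K$-point in each. Then $S$ satisfies the local condition in Theorem A (2). A Fubini--Study function is equal to its value at the Gauss point on all but finitely many of these discs. So an $\omega$-psh function is finite on all but countably many of them, and $S$ is not pluripolar. Hence $\sigma$-compactness is needed.

(2) A psh function $w$ on a connected open subset of $X_{\sm}^{\an}$ is finite on a dense set. To see this, let $\Omega$ be the interior of $\{w=-\infty\}$. Near any point $x$, the function \eqref{eq:twovalues} satisfies $u^\star=-\mathbf 1_\Omega$. By Lemma \ref{lem:glue} and Theorem \ref{thm:global} (2), $u(y_r)$ is continuous for $y$ in a connected neighborhood of $x$ and small $r>0$. It takes at most two values, so it is constant, and so is its limit $u^\star(y)$. Thus $\Omega$ is open and closed, hence empty.
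\end{remark}

\section{Green functions}\label{sec:green}

For $S\subset X^{\an}$ and $f\in C^0(X^{\an})$, let $V_{S,f}$ be the supremum of the $\omega$-psh functions that are at most $f$ on $S$. The first part of the next result is the analogue of Kellogg's theorem.

\begin{thm}\label{thm:kellogg}
Let $S$ be non-pluripolar.
\begin{enumerate}
\item The function $V_{S,f}$ is bounded, and $V_{S,f}^\star\le f$ on $S$ outside a pluripolar set.
\item Assume the envelope property. If $S$ is compact and none of its points is pluripolar, then $V_{S,f}$ is continuous and $\omega$-psh.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly $V_{S,f}\ge\min f$. If it were unbounded, there would be $\varphi_j\in\PSHo$ with $\varphi_j\le f$ on $S$ and $\sup\varphi_j\ge2^j$. Then $\sum_j2^{-j}(\varphi_j-\sup\varphi_j)\in\CP$ would equal $-\infty$ on $S$. The rest of (1) follows from Theorem \ref{thm:global} (1).

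In case (2), the exceptional set in (1) is empty. By compactness, for each $\epsilon>0$ there is a continuous $h\ge V_{S,f}^\star$ with $h\le f+\epsilon$ on $S$. Then $V_{S,f}\le\env(h)\le V_{S,f}+\epsilon$. The function $\env(h)$ is continuous, hence a uniform limit of elements of $\CH$ by Dini's theorem. The same is therefore true of $V_{S,f}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $x$ is not pluripolar, Theorem \ref{thm:kellogg} (1) gives $V_x^\star(x)=0$. Every $\varphi\in\PSHo$ satisfies $\varphi\le\varphi(x)+V_x$, so (2) holds. Conversely, by Proposition \ref{prop:thick} (3), each $\omega$-psh function is finite at all points $y_r$ with $r>0$. These points are dense in $X^{\an}$, so (2) implies (1).

Now assume the envelope property, which holds for smooth $X$ by Corollary \ref{cor:smooth}. Theorem \ref{thm:kellogg} (2) shows that (1) implies (3). If $\rho\in\PSHo$ and $\rho(x)=-\infty$, then $V_x\ge\rho+C$ for every $C$, so (3) implies (1).

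By \cite[Corollary C]{BGM22}, if the envelope property holds, $x$ is not pluripolar and $V_x$ is continuous, then $\MA(V_x)=\delta_x$. So (1) implies (4). (Psh metrics are defined there by decreasing nets. This changes neither $V_x$ nor the pluripolarity of $x$, since in both conventions $V_x$ is the supremum of $\psi-\psi(x)$ over $\psi\in\CH$.)

Finally, assume (4). For $\psi\in\CH$, integration by parts and Theorem \ref{thm:BJ} (1) give
\[
\psi(x)=\int\psi\,\MA(\varphi)\ge\int\psi\,\MA(0)-2n\sup|\varphi|\ge\sup\psi-C-2n\sup|\varphi|.
\]
This inequality passes to decreasing limits, so $x$ is not pluripolar.
\end{proof}

\section{Fekete points}\label{sec:fekete}

\subsection{The volume of a supremum}
The norm of uniform convergence on a set $S$ is the supremum norm of a weight that need not be continuous. Theorem \ref{thm:global} lets us compute its volume nonetheless.

\begin{prop}\label{prop:volume}
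Let $\CU\subset\CH$ be nonempty, uniformly bounded and stable under finite maxima, with supremum $u$. Then $\lim_mE_m(u)=\sup_{\varphi\in\CU}E(\varphi)$.
\end{prop}
\begin{proof}
By monotonicity, only the upper bound needs proof. Changing the Fubini--Study metric on $L$ shifts $E_m$ by a convergent sequence of constants. We may thus assume that $\max_i|z_i|=1$ for our fixed chart. Then $\|s\|_0=\max_\Sigma|s|$ by Proposition \ref{prop:thick} (4). Let $M$ bound $|\varphi|$ for all $\varphi\in\CU$.

Let $\rho$ be given by Theorem \ref{thm:global} (1). Fix $\delta\in(0,1)$ and $\varphi\in\CU$ with $u^\star+\delta\rho\le\varphi$. Since $u^\star-\varphi$ is usc, compactness gives $\rho'\in\CH$ with $\rho\le\rho'\le0$ and $u^\star+\delta\rho'\le\varphi+\delta$. Among the terms whose maximum is $\rho'$, choose $\sigma=\frac1k\log|\tau|+c$ with $\sup\sigma=\sup\rho'\ge\sup\rho$. Then
\[
\sigma\le0,\qquad u+\delta\sigma\le\varphi+\delta,\qquad\sigma\ge-C\ \text{ on }\Sigma,
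\]
where $C=C_\Sigma-\sup\rho$ does not depend on $\delta$.

Let $a=\lceil\delta m/k\rceil$ and $m'=m+ak$. For $s\in R_m$, these three inequalities give
\[
e^{akc}\|s\tau^a\|_{m'\varphi}\le e^{(M+1)ak}\|s\|_{mu},\qquad e^{akc}\|s\tau^a\|_0\ge e^{-Cak}\|s\|_0.
\]
We compute $\vol(\nrm_0,\nrm_{m'\varphi})$ on the subspace $\tau^aR_m\subset R_{m'}$ and on the quotient. On the quotient we use only $\varphi\ge-M$. The result is
\[
m'N_{m'}E_{m'}(\varphi)\ge mN_mE_m(u)-(M+1+C)akN_m-Mm'(N_{m'}-N_m).
\]
Divide by $mN_m$ and let $m\to\infty$. Since $m'/m\to1+\delta$, we get $\limsup_mE_m(u)\le E(\varphi)+O(\delta)$, with an implied constant independent of $\delta$ and $\varphi$. Now let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem C}
With Proposition \ref{prop:volume} in hand, we can follow the variational argument of \cite{BBW11}.

\smallskip
\textbf{Step 1.} For $f\in C^0(X^{\an})$, let $\CH_f$ be the directed set of $\psi\in\CH$ with $\psi\le f$ on $S$. Let $u_f$ be its supremum and let $F(f)=\sup_{\CH_f}E$. The function $u_f$ is bounded, by Theorem \ref{thm:kellogg} (1) applied to $\overline S$. We apply Proposition \ref{prop:volume} to the members of $\CH_f$ that lie above a fixed one, and obtain $E_m(u_f)\to F(f)$.

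We also have
\[
\|s\|_{mu_f}=\sup_S|s|e^{-mf}\qquad\text{for }s\in R_m.
\]
The inequality $\ge$ holds because $u_f\le f$ on $S$. For the other one, suppose that $|s|\le e^{m(f+c)}$ on $S$ with $c\in\Q$. Then $\max\{\frac1m\log|s|-c,-A\}\in\CH_f$ for large integers $A$, so $|s|\le e^{m(u_f+c)}$ everywhere.

\smallskip
\textbf{Step 2.} Let $\beta=s_1\wedge\dots\wedge s_{N_m}$. We claim that
\begin{equation}\label{eq:det}
\sup_{P\in S^{N_m}}|\det P|_f=\det\|\beta\|_{mu_f}.
\end{equation}
The ultrametric inequality gives $\le$. The left-hand side is positive, because by Step 1 no nonzero section vanishes on $S$. Let $\theta\in(0,1)$, and choose $P=(x_j)$ whose value is at least $\theta$ times the supremum. The $x_j$ are rational points, so $R_m$ has a basis $(\ell_j)$ with $\ell_j(x_i)=0$ for $i\ne j$ and $\bigwedge_j\ell_j=\beta$. Replacing $x_j$ by an arbitrary point of $S$ shows that $\|\ell_j\|_{mu_f}\le\theta^{-1}|\ell_j(x_j)|e^{-mf(x_j)}$. Hence $\det\|\beta\|_{mu_f}\le\theta^{-N_m}|\det P|_f$. Letting $\theta\to1$ proves \eqref{eq:det}.

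\smallskip
\textbf{Step 3.} Put
\[
D_m(P,f)=\frac1{mN_m}\log\frac{\det\|\beta\|_0}{|\det P|_f}.
\]
By \eqref{eq:det}, $\inf_PD_m(P,f)=E_m(u_f)$. So an asymptotically Fekete sequence satisfies $D_m(P_m,f)\to F(f)$. Let $h$ be in the span of $\CH$, and let $|t|\le1$. Since $D_m(P,f+th)=D_m(P,f)+t\int h\,d\mu_P$, Step 1 applied to $f+th$ gives
\[
\liminf_m\ t\int h\,d\mu_{P_m}\ge F(f+th)-F(f).
\]

Let $\mu$ be a weak cluster point of the net $(\MA(\psi))_{\psi\in\CH_f}$. If $\psi\in\CH_f$ and $\psi'\in\CH$ satisfies $\psi'\le\psi+th$, then $\psi'\in\CH_{f+th}$. Also $E(\psi)\to F(f)$ along the net. Hence Theorem \ref{thm:BJ} (2) gives
\[
F(f+th)-F(f)\ge t\int h\,d\mu-C_ht^2.
\]
Combine the last two inequalities, divide by $t$, and let $t\to0$ from each side. We obtain $\int h\,d\mu_{P_m}\to\int h\,d\mu$. The span of $\CH$ is dense in $C^0(X^{\an})$, so $\mu_{P_m}\to\mu$ weakly. Asymptotically Fekete sequences exist, so the cluster point $\mu$ is unique and the net converges to it. \qed

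\begin{remark}\label{rmk:padic}
Suppose that $K$ is a local field and that $S$ contains a nonempty open subset of $X_{\sm}(K)$. Then $\overline S$ is not pluripolar. Indeed, in a suitable chart, $\pi$ maps a compact subset $S'\subset S\cap Y(K)$ onto a ball $B\subset K^n$. Lagrange interpolation in each variable gives $c>0$ with $\sup_B|P|\ge c^{\deg P}|P(\eta)|$ for all $P\in K[t]$. We apply this to $P=a_d$, in the notation of the proof of Proposition \ref{prop:thick}. Part (4) of that proposition gives $|a_d(\eta)|\ge e^{-Cm}\|s\|_0^d$. Bounding the other roots as in \eqref{eq:upper} gives $|a_d(\pi(y))|\le e^{Cm}|s(y)|\,\|s\|_0^{d-1}$ for $y\in S'$. So $\sup_{S'}|s|\ge e^{-C'm}\|s\|_0$. By compactness of $S'$, there is then a constant $C''$ such that $\sup_{S'}\varphi\ge\sup\varphi-C''$ for all $\varphi\in\PSHo$.
\end{remark}

\end{document}
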